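\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\dd}{\,d}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\lb}{\label}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Rm}{Rm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}

\title[Geometric optics on Cartan--Hadamard manifolds]{The time scale of geometric optics on Cartan--Hadamard manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
This paper determines for how long geometric optics describes the wave and Schr\"{o}dinger propagators on Cartan--Hadamard manifolds of bounded geometry, in any dimension $n \geq 2$.

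At frequency $\lambda$, both kernels agree to leading order with the Euclidean ones, multiplied by Van Vleck's factor, over distances up to $\lambda^{1/3-\epsilon}$. The exponent $1/3$ is optimal. As a consequence, the Stein--Tomas estimate holds without loss for spectral windows of width $\lambda^{-1/3+\epsilon}$. In this generality, the previous scales were logarithmic.

We also construct such a manifold on which the $L^1 \to L^\infty$ estimate for Schr\"{o}dinger's equation fails by a power of the frequency at every nonzero time, although there are neither conjugate points nor trapped geodesics.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Setup}
Let $(\mc M, g)$ be a Cartan--Hadamard manifold of dimension $n \geq 2$, that is, a complete, simply connected manifold of nonpositive sectional curvature. Assume that it has bounded geometry:
\be\lb{bg}
\sup_{\mc M} |\nabla^k \Rm| < \infty \text{ for every } k \geq 0.
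\ee
No pinching, symmetry, or asymptotic structure is required. The universal cover of any closed manifold of nonpositive curvature is an example.

Denote the Jacobian of the exponential map by
$$
\Theta(x, y) = |\det d(\exp_x)_v|,\ y = \exp_x v.
$$
Then $\Theta(x, y) = \Theta(y, x) \geq 1$. The function $\Theta^{-1/2}$ is Van Vleck's factor.

Let $P = \sqrt{-\Delta}$, fix $\beta \in C^\infty_c((1/2, 2))$, and for $\lambda \geq 2$ consider the kernels of the wave and Schr\"{o}dinger propagators at frequency $\lambda$,
$$
W_\lambda(t, x, y) = [e^{itP} \beta(P/\lambda)](x, y),\ K_\lambda(t, x, y) = [e^{it\Delta} \beta(P/\lambda)](x, y).
$$
On $\R^n$ these are functions $W^0_\lambda(t, r)$ and $K^0_\lambda(t, r)$ of $r=|x-y|$. By stationary phase, for every $N$
\be\lb{eucl}
|W^0_\lambda(t, r)| \les B_N(t, r) := \lambda^n (1+\lambda|t|)^{-\frac{n-1}2} \big(1+\lambda\big||t|-r\big|\big)^{-N},\ |K^0_\lambda(t, r)| \les |t|^{-n/2}.
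\ee

Any two points of $\mc M$ are joined by exactly one geodesic, along which there are no conjugate points. Geometric optics therefore predicts that
$$
W_\lambda \approx \Theta^{-1/2} W^0_\lambda,\ K_\lambda \approx \Theta^{-1/2} K^0_\lambda.
$$
In particular, it predicts that waves disperse at least as fast on $\mc M$ as on $\R^n$. The problem is to find for how long this is true. Since Schr\"{o}dinger waves of frequency $\lambda$ have speed $2\lambda$, time $T$ for the wave equation corresponds to time $T/\lambda$ for Schr\"{o}dinger's equation.

\subsection{Results}
The first two theorems together show that the answer is $T=\lambda^{1/3}$, up to $\epsilon$ in the exponent.

\begin{theorem}\lb{thm1} Let $\mc M$ be a Cartan--Hadamard manifold satisfying (\ref{bg}), $0<\epsilon<1/3$, and $N \geq 0$. Uniformly in $\lambda \geq 2$ and $x, y \in \mc M$, with $r=d(x, y)$ and $\Theta=\Theta(x, y)$,
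\be\lb{wave}
|W_\lambda(t, x, y) - \Theta^{-1/2} W^0_\lambda(t, r)| \les \lambda^{-\epsilon} \Theta^{-1/2} B_N(t, r) + \lambda^{-N} \text{ for } |t| \leq \lambda^{1/3-\epsilon}
\ee
and
\be\lb{sch}
|K_\lambda(t, x, y) - \Theta^{-1/2} K^0_\lambda(t, r)| \les \lambda^{-\epsilon} \Theta^{-1/2} |t|^{-n/2} + \lambda^{-N} \text{ for } 0<|t| \leq \lambda^{-2/3-\epsilon}.
\ee
Hence on these intervals $|W_\lambda| \les \lambda^n(1+\lambda|t|)^{-\frac{n-1}2}$ and $|K_\lambda| \les |t|^{-n/2}$.
\end{theorem}

Beyond this scale, geometric optics does not even give an upper bound.

\begin{theorem}\lb{thm2} Let $n \geq 2$, $\beta(1)=1$, and let $\omega(\lambda) \to \infty$ arbitrarily slowly as $\lambda \to \infty$. There exist an $n$-dimensional Cartan--Hadamard manifold satisfying (\ref{bg}) and sequences $\lambda_J \to \infty$, $0 < t_J \leq \omega(\lambda_J) \lambda_J^{-2/3}$, such that
\be\lb{fail}
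\sup_{x, y} \frac {|K_{\lambda_J}(t_J, x, y)|}{t_J^{-n/2} \Theta(x, y)^{-1/2} + 1} \to \infty.
\ee
The same statement holds with $\Theta$ replaced by $1$ and $\lambda_J^{-2/3}$ replaced by $\lambda_J^{-1/2}$.
\end{theorem}

We deduce (\ref{sch}) from (\ref{wave}), so Theorem \ref{thm2} also shows that (\ref{wave}) cannot be extended to $|t| \leq \omega(\lambda) \lambda^{1/3}$. At a fixed time, the failure can be of polynomial size.

\begin{theorem}\lb{thm3} Let $n \geq 2$ and $\beta(1)=1$. There exist $\theta>0$, an $n$-dimensional Cartan--Hadamard manifold $\mc M$ satisfying (\ref{bg}), and $\lambda_J \to \infty$ such that, for every $t \ne 0$ and all $J$ large enough depending on $t$,
$$
\|e^{it\Delta} \beta(P/\lambda_J)\|_{L^1 \to L^\infty} \geq \lambda_J^\theta.
$$
Moreover, $e^{it\Delta}$ is not bounded from $L^1$ to $L^\infty$ for any $t$. One can take $\mc M$ to be the product of $\R^{n-2}$ and a surface of arbitrarily small total curvature.
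\end{theorem}

Theorem \ref{thm1} has the following consequences.

\begin{theorem}\lb{thm4} Let $\mc M$ and $\epsilon$ be as in Theorem \ref{thm1}. For $\lambda^{-1/3+\epsilon} \leq \delta \leq 1$ and $\frac {2(n+1)}{n-1} \leq q \leq \infty$,
\be\lb{st}
\|\mathbf 1_{[\lambda, \lambda+\delta]}(P)\|_{L^2 \to L^q} \les \lambda^{\frac {n-1} 2 - \frac n q} \delta^{1/2}.
\ee
For $\frac 2 p + \frac n q = \frac n 2$, $p \geq 2$, and $q<\infty$,
\be\lb{str}
\|e^{it\Delta} \beta(P/\lambda) f\|_{L^p([0, \lambda^{-2/3-\epsilon}], L^q)} \les \|f\|_{L^2}.
\ee
\end{theorem}

Two questions are not settled here. One is the endpoint $\epsilon=0$. The other concerns the weaker bound $|K_\lambda| \les |t|^{-n/2}$, without $\Theta$, whose time scale we only locate between $\lambda^{-2/3-\epsilon}$ and $\lambda^{-1/2}$. Note also that our examples are not covers of closed manifolds.

\subsection{History of the problem}
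On bounded wave times, (\ref{wave}) follows from Hadamard's parametrix. The corresponding Schr\"{o}dinger estimates, for $|t| \les \lambda^{-1}$, are in \cite{BuGeTz}. The approximation (\ref{sch}) goes back to \cite{Vle}.

For nonpositive curvature, B\'{e}rard \cite{Ber} bounded the coefficients of the parametrix by $e^{Cr}$; see also \cite{HasTac} and \cite{Kee}. Such bounds allow wave times up to $c \log \lambda$, the Ehrenfest time. To our knowledge, this was the longest time available under the hypotheses of Theorem \ref{thm1}.

The closest results to Theorem \ref{thm4} are in \cite{HSTZ}. There (\ref{st}) is proved for $\delta = 1/\log \lambda$ and $q>\frac {2(n+1)}{n-1}$, with a smaller gain at the critical exponent, and (\ref{str}) is proved on $[0, \lambda^{-1} \log \lambda]$. These results assume nonpositive curvature and bounded geometry, but not simple connectedness, and we do not improve on them for closed manifolds. The problem of polynomially thin windows is surveyed in \cite{Ger}.

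Whether semiclassical approximations survive past the Ehrenfest time is an old question. For chaotic systems, \cite{TomHel} and \cite{SeToHe} argued on numerical and heuristic grounds that they last for a power of the frequency. Schubert \cite{Sch} proved this up to time $c\lambda^{1/2}$, for Lagrangian states on surfaces of constant negative curvature. For uniformly hyperbolic flows, polynomial bounds on WKB amplitudes appear in \cite{NonZwo}. The scales $\lambda^{1/3}$ and $\lambda^{1/2}$ occur in \cite{ChrWun}, as lifetimes of quasimodes near degenerate closed geodesics.

Global estimates are known when there is a model at infinity. See \cite{AnkPie} for hyperbolic space and \cite{CheHas} and \cite{Che} for asymptotically hyperbolic manifolds. Small integrable perturbations of $\mathbb H^3$ are treated in \cite{Bec}, where $\Delta \Theta^{-1/2}$ is compared to $\Theta^{-1/2}$ by differentiating along Jacobi fields, which commute with the radial derivative. Section \ref{pos} uses this technique, with the sign of the curvature in place of smallness.

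On non-trapping asymptotically conic manifolds, losses in the $L^1 \to L^\infty$ estimate are governed by conjugate points, see \cite{HasWun} and \cite{JiaZha}. Theorem \ref{thm3} shows that this principle depends on the structure at infinity. Our examples are made of diverging lenses, each of which increases the amplitude on its axis, relative to geometric optics, by diffraction. The paraxial and thin lens approximations used to study them are standard in optics \cite{Goo}.

\section{Preliminaries}
\subsection{The distance function and Jacobi fields}\lb{prelim}
Fix $x \in \mc M$ and let
$$
r = d(x, \cdot),\ \Theta=\Theta(x, \cdot),\ \nu = \nabla r,\ U = \nabla \nu,\ \mc A X = \Rm(X, \nu)\nu.
$$
The operators $U$ and $\mc A$ are symmetric and $\mc A \leq 0$. One has
\be\lb{ric}
\nabla_\nu U + U^2 + \mc A = 0,\ \Delta r = \frac {n-1} r + \nu \log \Theta.
\ee
By the comparison theorems, $1 \leq \Theta \leq e^{Cr}$, and $0 \leq U \leq C$ for $r \geq 1$.

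By (\ref{bg}), in normal coordinates on $B(x, 2)$ the metric, its inverse, and all their derivatives are bounded uniformly in $x$, see \cite{Eic}. Hence so are all derivatives of $r^2$ and $\log \Theta$ on this ball. Local elliptic regularity also gives
\be\lb{sob}
\|u\|_{L^\infty} \les \|(1-\Delta)^n u\|_{L^2}.
\ee

Consider a point $y$ with $r(y)=\rho \geq 1$ and a unit vector $X \in T_y \mc M$. Parametrize the geodesic $xy$ by arclength $s$ and extend $X$ to $s \in [1, \rho]$ by solving $X'=UX$. By (\ref{ric}) $X''=-\mc A X$, so $X$ is a Jacobi field. Since $U \geq 0$,
\be\lb{mono}
|X(s)| \leq 1 \text{ for } 1 \leq s \leq \rho.
\ee

By Ricci's identity and (\ref{bg}), permuting the arguments of $\nabla^k f$ changes it by $O(\sum_{j=1}^{k-2} |\nabla^j f|)$. Write $X^k$ for $k$ copies of $X$. By polarization,
\be\lb{polar}
|\nabla^k f| \les \sup_{|X|=1} |\nabla^k f(X^k)| + \sum_{j=1}^{k-2} |\nabla^j f|.
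\ee
For the same reason, along the geodesic
\be\lb{along}
\frac d {ds} \nabla^k f(X^k) = \nabla^{k+1} f(X^k, \nu) + k \nabla^k f(X^{k-1}, UX) + O\Big(\sum_{j=1}^{k-1} |\nabla^j f|\Big).
\ee
Finally, let $\nu_i = \nabla^i \nu(X^i)$, so that $\nu_0=\nu$ and $\nu_1=UX$. Leibniz's rule reads
\be\lb{leib}
\nabla^k (\nu f)(X^k) = \sum_{i=0}^k \binom k i \nabla^{k-i+1} f(X^{k-i}, \nu_i).
\ee
The terms $i=0$ and $i=1$ in (\ref{leib}) are the two main terms in (\ref{along}).

\subsection{Notations}
\begin{itemize}
\item $a \les b$ stands for $a \leq Cb$. Constants may depend on the bounds (\ref{bg}), on $\epsilon$, on cutoff functions, and on orders of differentiation, but never on $x$, $y$, or $\lambda$.
\item $L = r \sqrt{1+\log r}$ for $r \geq 1$ and $L=1$ for $r \leq 1$.
\item $G_z(\xi) = (4\pi z)^{-d/2} e^{-|\xi|^2/4z}$ for $\xi \in \R^d$ and $\Re z>0$. On $\mc M$, $G_z$ is this expression with $d=n$ and $|\xi|=r$.
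\item $\mc E[f](r)$ is the kernel of $f(-\Delta_{\R^n})$ at distance $r$.
\item $\la \eta \ra = (1+\eta^2)^{1/2}$.
\end{itemize}

\section{Nonpositive sectional curvature}\lb{pos}
\subsection{Derivatives of the distance function}
Polynomial bounds already follow from (\ref{mono}). The right exponent comes from a gain in the third derivative of $r$.

\begin{proposition}\lb{dist} For $k \geq 3$ and $r \geq 1$, $|\nabla^k r| \les L^{k-2}/r$.
\end{proposition}
\begin{proof}
Let $k=3$ and let $X$ be as in Section \ref{prelim}. Differentiating (\ref{ric}) gives
$$
\nabla^2_{X, \nu} U + \nabla_{UX} U + (\nabla_X U) U + U \nabla_X U = -\nabla_X \mc A.
$$
Since $\nabla^3 r(X^3) = \la (\nabla_X U) X, X \ra$ and $\nabla^2_{\nu, X} U - \nabla^2_{X, \nu} U = [\Rm(\nu, X), U]$, it follows that
\be\lb{third}
\frac d {ds} \nabla^3 r(X^3) = \la [\Rm(\nu, X), U] X, X \ra - \la (\nabla_X \mc A) X, X \ra.
\ee
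The first term is $O(|UX|)$, as $U$ is symmetric.

For the second we use Glaeser's argument \cite{Gla}. At fixed $s$, let $X_\sigma$ and $Y_\sigma$ be the parallel transports of $X$ and $\nu + \sigma UX$ to the point $\exp(\sigma X)$, and let
$$
q(\sigma) = -\la \Rm(X_\sigma, Y_\sigma) Y_\sigma, X_\sigma \ra \geq 0.
$$
Then $q(0) = -\la \mc A X, X \ra$ and $q'(0) = -\la (\nabla_X \mc A) X, X \ra$. By (\ref{bg}) and (\ref{mono}), $q$ and $q''$ are bounded by some $C$ on $[-1, 1]$. Taking $\sigma = \pm \sqrt{q(0)/C}$ in $0 \leq q(0) + \sigma q'(0) + C\sigma^2$ gives $|q'(0)| \les \sqrt {q(0)}$. (If $q(0)=0$, then $q'(0)=0$ because $q \geq 0$.)

Therefore (\ref{third}) is $O(\sqrt E)$, where
$$
E = |UX|^2 - \la \mc A X, X \ra = \tfrac 1 2 (|X|^2)''.
$$
Integrating by parts and using $(|X|^2)' \geq 0$,
$$
\int_1^\rho (1+\rho-s) E(s) \dd s \leq \la UX, X \ra(\rho) + \tfrac 1 2 |X(\rho)|^2 \les 1.
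$$
By Cauchy--Schwarz, $\int_1^\rho \sqrt E \dd s \les \sqrt{\log \rho}$. The value of $\nabla^3 r(X^3)$ at $s=1$ is bounded, so (\ref{polar}) gives $|\nabla^3 r| \les \sqrt{1+\log r} = L/r$.

Now let $k \geq 4$ and assume the result for lower orders. For $f=r$ the left side of (\ref{leib}) vanishes and the terms on the right are $\binom k i \la \nu_{k-i}, \nu_i \ra$, which are symmetric under $i \mapsto k-i$. Hence (\ref{along}) becomes
$$
\frac d {ds} \nabla^k r(X^k) = -\frac 1 2 \sum_{i=2}^{k-2} \binom k i \la \nu_{k-i}, \nu_i \ra + O\Big(\sum_{j=1}^{k-1} |\nabla^j r|\Big).
$$
Here $|\nu_i| \les L^{i-1}/r$, so the right side is $O(L^{k-2}/r^2 + L^{k-3}/r + 1) = O(L^{k-2}/r^2)$. This bound is nondecreasing in $r$. Integrating and using (\ref{polar}) completes the induction.
\end{proof}

\begin{proposition}\lb{transport} Let $B(r) \geq 1$ be nondecreasing. Let $f$ be smooth on $\{r \geq 1\}$, with all derivatives bounded on $\{r=1\}$. If $|\nabla^k (\nu f)| \les B L^k/r$ for all $k \geq 1$, then $|\nabla^k f| \les B L^k$ for all $k \geq 1$.
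\end{proposition}
\begin{proof}
By (\ref{along}), (\ref{leib}), Proposition \ref{dist}, and induction on $k$,
$$
\Big|\frac d {ds} \nabla^k f(X^k)\Big| \les |\nabla^k(\nu f)| + \sum_{i=2}^k |\nabla^{k-i+1} f| \frac {L^{i-1}} r + \sum_{j=1}^{k-1} |\nabla^j f| \les \frac {BL^k} r.
$$
Both sums are empty when $k=1$. The last expression is nondecreasing in $r$, so we can again integrate and apply (\ref{polar}).
\end{proof}

\subsection{The Hadamard coefficients}
Let
$$
\mc L = \Theta^{1/2} \Delta \Theta^{-1/2} = \Delta - \nabla \log \Theta \cdot \nabla - \tfrac 1 2 \Delta \log \Theta + \tfrac 1 4 |\nabla \log \Theta|^2.
$$
The Hadamard coefficients are $\Theta^{-1/2} b_j$, where $b_0=1$ and
\be\lb{bj}
b_j(\exp_x v) = \int_0^1 s^{j-1} (\mc L b_{j-1})(\exp_x sv) \dd s, \text{ so that } (r\nu + j) b_j = \mc L b_{j-1}.
\ee

\begin{proposition}\lb{coef} On $\mc M$, $|\nabla^k \log \Theta| \les L^k$ for $k \geq 1$ and $|\nabla^k b_j| \les L^{2j+k}$ for $j, k \geq 0$.
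\end{proposition}
\begin{proof}
On $B(x, 2)$ this follows from (\ref{bj}) and Section \ref{prelim}. Let $r \geq 1$. By Proposition \ref{dist}, $|\nabla^k r^a| \les r^a L^k$ for any real $a$. By the same proposition and (\ref{ric}), $|\nabla^k (\nu \log \Theta)| \les L^k/r$ for $k \geq 1$. Proposition \ref{transport} with $B=1$ gives the first claim.

If the second claim holds for $j-1$, then $|\nabla^k \mc L b_{j-1}| \les L^{2j+k}$. As $\nu(r^j b_j) = r^{j-1} \mc L b_{j-1}$,
$$
|\nabla^k \nu (r^j b_j)| \les r^{j-1} L^{2j+k},\ k \geq 0.
$$
Integration for $k=0$, and Proposition \ref{transport} with $B = r^j L^{2j}$ for $k \geq 1$, give $|\nabla^k (r^j b_j)| \les r^j L^{2j+k}$. It remains to multiply by $r^{-j}$.
\end{proof}

\subsection{Functions of the Laplacian}
Let $T = 20 \lambda^{1/3-\epsilon}$. We shall use that
\be\lb{small}
L^2 \les (1+r)^{2+\epsilon},\ T^{3+\epsilon}/\lambda \les \lambda^{-\epsilon}.
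\ee

\begin{proposition}\lb{expansion} Let $f \in C^\infty_c((0, 4\lambda^2))$ satisfy $|f^{(k)}| \les (T/\lambda)^k$ for all $k \geq 0$. For every $N$ there exists $m=m(n, \epsilon, N)$ such that
$$
f(-\Delta)(x, \cdot) = \Theta^{-1/2} \sum_{j=0}^m (-1)^j b_j \, \mc E[f^{(j)}](r) + O(\lambda^{-N}).
$$
\end{proposition}
\begin{proof}
We use the heat parametrix of \cite{MinPle} at complex times. By (\ref{ric}), for any smooth $b$
$$
(\partial_z - \Delta)(\Theta^{-1/2} G_z z^j b) = \Theta^{-1/2} G_z [z^{j-1} (r\nu + j) b - z^j \mc L b].
$$
Thus by (\ref{bj})
$$
H_z = \Theta^{-1/2} G_z \sum_{j=0}^m z^j b_j \text{ satisfies } (\partial_z - \Delta) H_z = -z^m F_z,\ F_z = \Theta^{-1/2} G_z \mc L b_m.
$$
The volume element in normal coordinates is $\Theta \dd v$. Therefore
\be\lb{cancel}
\|\Theta^{-1/2} u(r)\|_{L^2(\mc M)} = \|u(|v|)\|_{L^2(\R^n)}.
\ee
In particular, by Propositions \ref{dist} and \ref{coef}, $H_z$, $F_z$, and all their derivatives are in $L^2$, and they depend holomorphically on $z$. For large $m$ and $\Re z>0$,
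\be\lb{duh}
e^{z\Delta}(x, \cdot) - H_z = z^{m+1} \int_0^1 s^m e^{(1-s)z\Delta} F_{sz} \dd s.
\ee
Indeed, for $z>0$ this is Duhamel's formula, since $H_s$ is an approximate identity at $x$ as $s \downarrow 0$. Both sides are holomorphic in $z$.

Take $z = \lambda^{-2}+i\sigma$. For the rest of the proof, exponents denoted by $C$ depend only on $n$. For $0<s \leq 1$ one has $|sz| \geq s\lambda^{-2}$ and $\Re (sz)^{-1} \geq (\lambda|z|)^{-2}$. By Propositions \ref{dist} and \ref{coef},
$$
|(1-\Delta)^n F_{sz}| \les (\lambda^2/s)^C \Theta^{-1/2} L^{2m+C} \exp\Big(-\frac {r^2}{4\lambda^2|z|^2}\Big).
$$
By (\ref{small}) and (\ref{cancel}), the $L^2$ norm of this function is $O((\lambda^2/s)^C (1+\lambda|z|)^{(2+\epsilon)m+C})$.

Let $\Omega = 1+\lambda|\sigma|/T$, so that $\lambda|z| \leq T\Omega$. The operator $e^{(1-s)z\Delta}$ is a contraction on $L^2$. For large $m$, (\ref{sob}), (\ref{duh}), and (\ref{small}) give
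\be\lb{heat}
\|e^{z\Delta}(x, \cdot) - H_z\|_{L^\infty} \les \lambda^C (T^{3+\epsilon}/\lambda)^m \Omega^{4m+C} \les \lambda^{C-\epsilon m} \Omega^{4m+C}.
\ee

Write $e^{\mu/\lambda^2} f(\mu) = \int_\R \tilde f(\sigma) e^{-i\sigma \mu} \dd \sigma$. Integration by parts shows that $|\tilde f| \les \lambda^2 \Omega^{-k}$ for every $k$. Since
$$
(-1)^j f^{(j)}(\mu) = \int_\R \tilde f(\sigma) z^j e^{-z\mu} \dd \sigma,
$$
we have $f(-\Delta) = \int \tilde f e^{z\Delta} \dd \sigma$ and $(-1)^j \mc E[f^{(j)}] = \int \tilde f z^j G_z \dd \sigma$. Integrate (\ref{heat}) against $\tilde f$ and take $m$ large.
\end{proof}

\section{Diverging lenses}
\subsection{A one-dimensional model}
Let $\Sigma = \{e^{i\alpha} \eta \mid \eta \in \R,\ 0 \leq \alpha \leq \pi/8\}$. By a \emph{profile} we mean a convex function $w: \R \to [0, \infty)$, with $w(0)=0$, that extends holomorphically to a neighborhood of $\Sigma$ and has $\Im w \geq 0$ on $\Sigma$. Its \emph{gain} is
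\be\lb{gain}
I(w) = (4\pi i)^{-1/2} \int_{e^{i\pi/8} \R} e^{i\eta^2/4 + iw(\eta)} \dd \eta = \int_\R G_\varrho(\eta) e^{iw(e^{i\pi/8} \eta)} \dd \eta,\ \varrho = e^{i\pi/4}.
\ee
Geometric optics predicts the value $(1+2w''(0))^{-1/2}$ for $|I(w)|$. The next two profiles exceed it.

\begin{proposition}\lb{profiles} For small $\kappa>0$,
$$
w_{\mathrm{IV}}(\eta) = \eta^2/4 + \kappa \eta^3 + 2\kappa^2 \eta^4,\ w_{\mathrm{VI}}(\eta) = \kappa \eta^6
$$
are profiles, with $|I(w_{\mathrm{IV}})| > 2^{-1/2}$ and $|I(w_{\mathrm{VI}})|>1$.
\end{proposition}
\begin{proof}
Clearly $w_{\mathrm{VI}}$ is a profile. The sixth moment of $(4\pi i)^{-1/2} e^{i\eta^2/4}$ along the contour is $15 (2i)^3$, so $I(w_{\mathrm{VI}}) = 1 + 120 \kappa + O(\kappa^2)$.

For every real $\kappa$, $w_{\mathrm{IV}}'' = \frac 1 2 + 6\kappa\eta + 24\kappa^2\eta^2 \geq \frac 1 8$. Also
$$
\Im w_{\mathrm{IV}}(e^{i\alpha} \eta) = \eta^2 \big(\tfrac 1 4 \sin 2\alpha + \kappa \eta \sin 3\alpha + 2 (\kappa \eta)^2 \sin 4\alpha\big) \geq 0
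$$
for $0 \leq \alpha \leq \pi/8$, because the discriminant is $\sin^2 3\alpha - 2 \sin 2\alpha \sin 4\alpha = 2\sin^2 \alpha - \sin^2 3\alpha \leq 0$.

So $w_{\mathrm{IV}}$ is a profile and, by dominated convergence, its gain is a smooth even function of $\kappa$. Let $\mathbf E$ be integration against $(2\pi i)^{-1/2} e^{i\eta^2/2}$ along the contour, so that $\mathbf E \eta^{2k} = i^k (2k-1)!!$. Then
$$\begin{aligned}
\sqrt 2 I(w_{\mathrm{IV}}) = \mathbf E e^{i\kappa \eta^3 + 2i\kappa^2 \eta^4} &= 1 + \kappa^2 \mathbf E \big(2i\eta^4 - \tfrac 1 2 \eta^6\big) + \kappa^4 \mathbf E\big(-2\eta^8 - i\eta^{10} + \tfrac 1 {24} \eta^{12}\big) + O(\kappa^6) \\
&= 1 + \tfrac {3i} 2 \kappa^2 + \big(-210 + 945 - \tfrac {10395}{24}\big) \kappa^4 + O(\kappa^6).
\end{aligned}$$
Hence $2|I(w_{\mathrm{IV}})|^2 = 1 + 606 \kappa^4 + O(\kappa^6)$.
\end{proof}

When lenses are placed at well separated scales, their gains multiply. Take profiles $w_1, \ldots, w_J$ and positive times $\tau_0, \ldots, \tau_{J+1}$ with $\tau_j \geq R \tau_{j-1}$. Define
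\be\lb{model}
\phi_j(\eta) = w_j(\eta/\sqrt{\tau_j}),\ v_0 = G_{\tau_0},\ v_j = e^{i\phi_j} e^{i\tau_j \partial_\eta^2} v_{j-1},\ Z = \int_\R v_0 \, e^{i\tau_{J+1} \partial_\eta^2} v_J \dd \eta.
\ee

\begin{proposition}\lb{cascade} There exist absolute constants $c_0, C_0>0$ and $R_0 \geq 2$ such that, if $R \geq R_0$ and $|I(w_j)| \geq \iota \geq 1/2$ for all $j$, then
$$
|Z| \geq c_0 \tau_{J+1}^{-1/2} (\iota - C_0 R^{-1/2})^J.
$$
\end{proposition}
\begin{proof}
First we rotate the contours. Replace each $i\tau_j$, $j \geq 1$, by $i\tau_j + \sigma$ in the propagators, with $\sigma>0$. Then $Z$ becomes an absolutely convergent integral $\int_{\R^{J+2}} \Phi(\boldsymbol \eta) \dd \boldsymbol \eta$ of a product of Gaussians and factors $e^{i\phi_j}$. Since $|e^{i\phi_j}| \leq 1$ on $\Sigma$, the function $\zeta \mapsto \zeta^{J+2} \int \Phi(\zeta \boldsymbol \eta) \dd \boldsymbol \eta$ is continuous for $\zeta \ne 0$, $0 \leq \arg \zeta \leq \pi/8$, and holomorphic in the interior. It is constant for $\zeta>0$, hence constant. Taking $\zeta=e^{i\pi/8}$ and letting $\sigma \to 0$,
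$$
Z = \int_\R G_{\varrho \tau_{J+1} + \tau_0/\varrho} \, \tilde v_J \dd \eta, \text{ where } \tilde v_0 = G_{\tau_0/\varrho},\ \tilde v_j = e^{i\phi_j(e^{i\pi/8}\eta)} (G_{\varrho \tau_j} * \tilde v_{j-1}).
$$

Let $\mu_j = \int \tilde v_j$ and $M_j = \int (1+|\eta|/\sqrt{\tau_j}) |\tilde v_j|$. For all $\eta' \in \R$ and $\tau>0$,
$$
\int_\R (1+|\eta|/\sqrt \tau) |G_{\varrho \tau}(\eta-\eta') - G_{\varrho \tau}(\eta)| \dd \eta \les |\eta'|/\sqrt \tau.
$$
Thus, for an absolute constant $C_1 \geq 1$, we have $\mu_0=1$, $M_0 \leq C_1$, and
$$
|\mu_j - I(w_j) \mu_{j-1}| \leq C_1 R^{-1/2} M_{j-1},\ M_j \leq C_1 |\mu_{j-1}| + C_1 R^{-1/2} M_{j-1}.
$$
Let $C_0 = 8C_1^2$ and suppose that $C_0 R^{-1/2} \leq 1/4$. If $M_{j-1} \leq 8C_1 |\mu_{j-1}|$, then
$$
|\mu_j| \geq (\iota - C_0 R^{-1/2}) |\mu_{j-1}| \geq |\mu_{j-1}|/4,\ M_j \leq 2C_1 |\mu_{j-1}| \leq 8C_1 |\mu_j|.
$$
By induction these inequalities hold for all $j$.

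The Gaussian in the formula for $Z$ has size $\tau_{J+1}^{-1/2}$ at $0$ and Lipschitz constant $O(\tau_{J+1}^{-1})$. Therefore $|Z| \geq \tau_{J+1}^{-1/2} (c|\mu_J| - CR^{-1/2} M_J)$, which proves the result for large $R_0$.
\end{proof}

\subsection{Lenses as metrics}
On $\R^n$, with coordinates $(\xi, \eta) \in \R^{n-1} \times \R$, consider
\be\lb{metric}
g = A(\xi_1, \eta)^2 d\xi_1^2 + d\xi_2^2 + \ldots + d\xi_{n-1}^2 + d\eta^2,
\ee
where $A \geq 1$ is smooth and convex in $\eta$. This is the product of $\R^{n-2}$ and a complete surface of curvature $-A_{\eta\eta}/A \leq 0$, so it is a Cartan--Hadamard manifold.

Let $\chi(s) = c \exp(-\frac 1 {s(1-s)})$ on $(0, 1)$ and $\chi=0$ elsewhere, with $\int \chi = 1$. Note that $|\chi^{(k)}| \les \chi^{1-\gamma}$ for every $k$ and $\gamma \in (0, 1)$.

\begin{proposition}\lb{bounded} Suppose that on some range of $\xi_1$ one has $A = 1 + \chi((\xi_1-b)/D) \psi(\eta)$, where $D \geq 1$, $\psi \geq 0$, and $|\psi^{(j)}| \leq C_j (1+\psi)^{5/6}$ for $j \geq 1$. Then $|\nabla^k \Rm|$ is bounded there in terms of $k$ and the $C_j$ alone.
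\end{proposition}
\begin{proof}
Let $q_{ij} = \chi^{(i)} \psi^{(j)}/A$. The curvature of the surface is $-q_{02}$, and the connection coefficients of its orthonormal frame $A^{-1} \partial_{\xi_1}$, $\partial_\eta$ are $0$ and $\pm q_{01}$. Moreover
$$
\partial_\eta q_{ij} = q_{i, j+1} - q_{ij} q_{01},\ D \partial_{\xi_1} q_{ij} = q_{i+1, j} - q_{ij} q_{10},\ \partial_\eta A^{-1} = -A^{-1} q_{01},\ D\partial_{\xi_1} A^{-1} = -A^{-1} q_{10}.
$$
So the components of $\nabla^k \Rm$ are sums of products of $D^{-1}$, $A^{-1}$, and the $q_{ij}$, and each product contains a factor $q_{ij}$ with $j \geq 1$. They vanish where $\chi=0$. Elsewhere $\chi(1+\psi) \les A$, so $|q_{i0}| \les \chi^{-\gamma}$ and $|q_{ij}| \les \chi^{1/6-\gamma}$ for $j \geq 1$. Take $\gamma$ small depending on $k$.
\end{proof}

We now realize (\ref{model}) by a metric. Assume $\tau_0 \leq 1$. Given a duration $0<h \leq 1/J$ and a frequency $\Lambda$, let
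$$
s_j = \tau_1 + \ldots + \tau_j + (j-1) h,\ t = \tau_1 + \ldots + \tau_{J+1} + Jh,\ \mc I = \bigcup_{j=1}^J [s_j, s_j+h],
$$
and
\be\lb{block}
V(s, \eta) = \frac 1 h \sum_{j=1}^J \chi\Big(\frac {s-s_j} h\Big) \phi_j(\eta),\ a(\xi_1, \eta) = \frac 1 {2\Lambda^2} V\Big(\frac {\xi_1}{2\Lambda}, \eta\Big).
\ee
A \emph{block} is the region $|\xi_1| \leq \Lambda^2$, with the metric (\ref{metric}) for $A=1+a$.

Define $v(s)$ for $0 \leq s \leq t$ by $v(0)=v_0$ and
$$
iv_s + Vv = 0 \text{ for } s \in \mc I,\ iv_s + v_{\eta\eta} = 0 \text{ for } s \notin \mc I.
$$
Then $v(t) = e^{i\tau_{J+1}\partial_\eta^2} v_J$, and the set of functions $\{v(s)\}$ does not depend on $h$. Let $Q \geq J + \tau_0^{-1}$ be such that, for all $j$ and $s$,
\be\lb{Q}
|\phi_j| + |\phi_j'| \leq Q \la \eta \ra^6,\ \sum_{k=0}^2 \|\la \eta \ra^{15} \partial_\eta^k v(s)\|_{L^2(\R)} \leq Q.
\ee

Fix $\chi_0 \in C^\infty_c((-1, 1))$ with $0 \leq \chi_0 \leq 1$ and $\chi_0=1$ on $[-1/2, 1/2]$. With $e_1=(1, 0, \ldots, 0)$, let
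$$
\Psi(s, \xi) = \chi_0(\xi_1/\sqrt \Lambda) G_{\tau_0+is}(\xi),\ f_0 = e^{i\Lambda \xi_1} \Psi(0, \xi) v_0(\eta),\ f_1 = e^{i\Lambda \xi_1} \Psi(0, \xi-2\Lambda t e_1) v_0(\eta).
$$

\begin{proposition}\lb{paraxial} Let $\Lambda \geq \max((Q/h)^2, 2t+1)$ and let $g$ be any metric (\ref{metric}) that contains this block. Let $\beta$ be any bounded Lipschitz function with $\beta(1)=1$. Then $\|f_0\|_{L^1}, \|f_1\|_{L^1} \leq 1$ and
$$
|\la e^{it\Delta} \beta(P/\Lambda) f_0, f_1 \ra| \geq c|Z| - CQ^{2n+3} (h + h^{-2} \Lambda^{-1/2}),
$$
where $c, C>0$ depend only on $n$, $\beta$, and an upper bound for $t$.
\end{proposition}
\begin{proof}
As $\sqrt \Lambda \leq \Lambda \tau_0$, both $f_0$ and $f_1$ are supported where $A=1$. They are dominated by Gaussians of mass one, which gives the $L^1$ bounds. Consider
$$
u(s) = e^{i\Lambda \xi_1 - i\Lambda^2 s} \Psi(s, \xi - 2\Lambda s e_1) v(s, \eta),\ 0 \leq s \leq t.
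$$
It is supported in the block and $u(0)=f_0$. Let the subscript $1$ denote a derivative in $\xi_1$. Since
$$
\Delta = \Delta_\xi + \partial_\eta^2 + (A^{-2}-1) \partial_{\xi_1}^2 - A^{-3} a_1 \partial_{\xi_1} + A^{-1} a_\eta \partial_\eta,
$$
we obtain
$$\begin{aligned}
e^{-i\Lambda \xi_1 + i\Lambda^2 s} (i\partial_s + \Delta) u &= \mathbf 1_{\mc I}(s) \Psi v_{\eta\eta} + (i\Psi_s + \Delta_\xi \Psi) v + (2\Lambda^2 a - V(s, \eta)) \Psi v + \Lambda^2 (1-A^{-2}-2a) \Psi v \\
&\quad + (A^{-2}-1)(2i\Lambda \Psi_1 + \Psi_{11}) v - A^{-3} a_1 (i\Lambda \Psi + \Psi_1) v + A^{-1} a_\eta \Psi v_\eta.
\end{aligned}$$
Here $|A^{-2}-1| \leq 2a$ and $|1-A^{-2}-2a| \leq 3a^2$. On the support of $u$ one has $|\xi_1/2\Lambda - s| \leq \Lambda^{-1/2}$, so by (\ref{Q})
$$
|a|+|a_\eta| \les \frac {Q \la \eta \ra^6}{\Lambda^2 h},\ |a_1| \les \frac {Q \la \eta \ra^6}{\Lambda^3 h^2},\ |2\Lambda^2 a - V(s, \eta)| \les \frac {Q \la \eta \ra^6}{\Lambda^{1/2} h^2}.
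$$
The volume density is $A \les \la \eta \ra^6$. Also $\|\Psi(s)\|_{H^2} \les Q^n$ and $\|i\Psi_s + \Delta_\xi \Psi\|_{L^2} \les \Lambda^{-1/2} Q^n$.

By (\ref{Q}), the first of the seven terms has $L^2(\mc M)$ norm $O(\mathbf 1_{\mc I} Q^{n+1})$ and the others have norm $O(Q^{n+3} h^{-2} \Lambda^{-1/2})$. As $|\mc I| \leq Qh$, Duhamel's formula gives
$$
\|e^{it\Delta} f_0 - u(t)\|_{L^2} \les Q^{n+3} (h + h^{-2} \Lambda^{-1/2}).
$$
Next, $|\beta(\tau)-1| \les |\tau^2-1|$ for $\tau \geq 0$, so
$$
\|\beta(P/\Lambda) f_0 - f_0\|_{L^2} \les \Lambda^{-2} \|(\Delta+\Lambda^2) f_0\|_{L^2} \les Q^{n+1} \Lambda^{-1}.
$$
Finally $\|f_1\|_{L^2} \les Q^n$, $|Z| \leq Q^2$, and
$$
|\la u(t), f_1 \ra| = |Z| \Big|\int \Psi(t, \xi) \Psi(0, \xi) \dd \xi\Big| = |Z| \big|G_{2\tau_0+it}(0) + O(Q^{2n} \Lambda^{-1/2})\big|.
$$
The modulus of $G_{2\tau_0+it}(0)$ is bounded below, and the result follows.
\end{proof}

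\section{From kernel estimates to the main theorems}
\subsection{The wave and Schr\"{o}dinger propagators}
\begin{proof}[Proof of Theorem \ref{thm1}]
Let $|t| \leq T = 20\lambda^{1/3-\epsilon}$ and $f(\mu) = e^{it\sqrt \mu} \beta(\sqrt \mu/\lambda)$. Then
$$
f^{(j)}(\mu) = (T/\lambda)^j e^{it\sqrt \mu} \beta_j(\sqrt \mu/\lambda),
$$
where $\beta_j$ stays in a bounded subset of $C^\infty_c((1/2, 2))$ as $t$ and $\lambda$ vary. Thus Proposition \ref{expansion} applies, and its term $j=0$ is $\Theta^{-1/2} W^0_\lambda$. By Proposition \ref{coef} and (\ref{small}),
$$
|b_j| \les (1+r)^{(2+\epsilon)j} \les T^{(2+\epsilon)j} \big(1+\lambda\big||t|-r\big|\big)^{3j}.
$$
Using (\ref{eucl}) for $\beta_j$, with $N+3j$ in place of $N$, we get
$$
|b_j \, \mc E[f^{(j)}]| \les (T^{3+\epsilon}/\lambda)^j B_N \les \lambda^{-\epsilon j} B_N.
$$
This proves (\ref{wave}), in fact for $|t| \leq T$.

Now let $0<|t| \leq T/(20\lambda)$. Take $\tilde \beta \in C^\infty_c((1/4, 4))$ equal to $1$ on $[1/2, 2]$ and let
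$$
k(\sigma) = \frac 1 {2\pi} \int_\R e^{-i\sigma \tau - it\tau^2} \tilde \beta(\tau/\lambda) \dd \tau.
$$
By the spectral theorem $K_\lambda(t) = \int k(\sigma) W_\lambda(\sigma) \dd \sigma$, and likewise on $\R^n$. Van der Corput's lemma gives $|k| \les |t|^{-1/2}$. Outside the set $\lambda|t|/4 \leq |\sigma| \leq 10\lambda|t|$, integration by parts gives $|k| \les \lambda (1+\lambda|\sigma|+\lambda^2|t|)^{-M}$ for every $M$. Consequently, for $N \geq 2$,
$$
\int_\R |k(\sigma)| B_N(\sigma, r) \dd \sigma \les |t|^{-1/2} \lambda^{n-1} (\lambda^2|t|)^{-\frac{n-1}2} + \lambda^n (1+\lambda^2|t|)^{-n/2} \les |t|^{-n/2}.
$$
In addition, $\|k\|_{L^1} \les \lambda$ and $\int_{|\sigma| \geq T} |k| \les \lambda^{-M}$ for every $M$.

For $|\sigma| \leq T$ apply (\ref{wave}). For $|\sigma| \geq T$ use $|W_\lambda| + |W^0_\lambda| \les \lambda^{4n}$, which follows from (\ref{sob}) and duality. Since $N$ is arbitrary, this proves (\ref{sch}).
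\end{proof}

The passage from (\ref{wave}) to (\ref{sch}) works for any $1 \leq T \leq 20\lambda$. This justifies the remark following Theorem \ref{thm2}.

\subsection{Optimality of the time scale}
\begin{proof}[Proof of Theorem \ref{thm2}]
For the first statement let $m=4$ and $w_j=w_{\mathrm{IV}}$ for all $j$. For the second let $m=6$ and $w_j=w_{\mathrm{VI}}$. By Proposition \ref{profiles} we can fix $R \geq R_0$ such that $\iota' = |I(w_j)| - C_0 R^{-1/2}$ exceeds $2^{-1/2}$ when $m=4$ and exceeds $1$ when $m=6$.

Given $J \geq 2$, let $\tau_j = R^{j-J-1}$ for $1 \leq j \leq J+1$, so that $1 \leq t \leq 3$. For any $\tau_0 \leq \tau_1/R$, Proposition \ref{cascade} gives $|Z| \geq c_0 (\iota')^J$. We choose $\tau_0$, then $h$, then $\Lambda$, all depending on $J$. Implicit constants are independent of $J$.

\emph{The Jacobian.} Let $m=4$. Since $\phi_j''(0) = 1/(2\tau_j)$, there exists $\rho \in (0, 1)$, depending on $J$, such that $\phi_j'' \geq (1-1/J)/(2\tau_j)$ on $[-\rho, \rho]$ for all $j$. We claim that for large $\Lambda$
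\be\lb{jac}
\Theta(x, y) \ges 2^J \text{ if } |x| \leq \rho \text{ and } |y - (2\Lambda t e_1, 0)| \leq \rho.
\ee
The flat factor does not affect $\Theta$, so we may assume $n=2$. Then $\Theta = \mc J(d)/d$, where $d = d(x, y) \les \Lambda$ and, along the geodesic $xy$,
$$
\mc J'' = (A_{\eta\eta}/A) \mc J,\ \mc J(0)=0,\ \mc J'(0)=1.
$$
Both $\mc J$ and $\mc J'$ are nondecreasing.

The lines $\xi_1 = \text{const}$ are geodesics, so $xy$ crosses the lenses in order and stays in the block. It also stays in $|\eta| \leq \rho$, since $\nabla^2 \eta = A A_\eta \, d\xi_1^2$ and $\eta A_\eta \geq 0$ make $\eta^2$ convex. Arclength satisfies $ds \geq A |d\xi_1|$, so across the $j$-th lens
$$
\int \frac {A_{\eta\eta}} A \dd s \geq \frac 1 \Lambda \min_{|\eta| \leq \rho} \phi_j'' \geq \frac {1-1/J}{2\Lambda \tau_j}.
$$
This lens is preceded by a flat stretch of length at least $2\Lambda \tau_j - \rho \geq (1-1/J) 2\Lambda \tau_j$. Hence it multiplies $\mc J'$ by at least $1+(1-1/J)^2 \geq 2(1-1/J)$. The last flat stretch is longer than $\Lambda$, so $\mc J(d) \ges 2^J \Lambda$. This proves (\ref{jac}).

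Choose $\tau_0$ so small that the mass of $G_{\tau_0}$ outside the ball of radius $\rho$ in $\R^n$ is at most $2^{-J}$. Since $\Theta \geq 1$ everywhere,
\be\lb{upper}
\iint \Theta(x, y)^{-1/2} |f_0(x)| |f_1(y)| \dd x \dd y \les 2^{-J/2}.
\ee
When $m=6$ this step is not needed and we take $\tau_0=\tau_1/R$.

\emph{The kernel.} The $\phi_j$ are polynomials, so $\{v(s)\}$ is bounded in the Schwartz class. Thus (\ref{Q}) holds for some $Q$ independent of $h$ and $\Lambda$. Fix $h$ so small that, by Proposition \ref{paraxial}, for all large $\Lambda$
\be\lb{lower}
|\la e^{it\Delta} \beta(P/\Lambda) f_0, f_1 \ra| \ges (\iota')^J.
\ee

\emph{Rescaling.} The metric $\ell^2 g$ again has the form (\ref{metric}), in the coordinates $(\ell \xi, \ell \eta)$. First take $\ell = \ell_0 = \Lambda^{-2/m}$. By (\ref{block}), the $j$-th lens then has the form in Proposition \ref{bounded}, with
$$
D = 2\Lambda \ell_0 h,\ \psi(\eta) = (2h)^{-1} \ell_0^m \phi_j(\eta/\ell_0).
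$$
As $\Lambda \to \infty$, we have $D \to \infty$, while $\psi$ is a nonnegative polynomial of degree $m \leq 6$ with a fixed positive leading coefficient and bounded lower coefficients. By Proposition \ref{bounded}, each $|\nabla^k \Rm|$ is bounded independently of $\Lambda$.

Therefore there exists $D_J \geq 1$, independent of $\Lambda$, such that for $\ell = D_J \ell_0$ the rescaled block has $|\nabla^k \Rm| \leq 1$ for all $k \leq J$. Let
$$
\lambda_J = \Lambda/\ell,\ t_J = \ell^2 t \leq 3D_J^2 \lambda_J^{-4/(m+2)}.
$$
Now fix $\Lambda$ large enough for all of the above and for $\lambda_J \geq J$, $\omega(\lambda_J) \geq 3D_J^2$, and $\ell^n \leq 2^{-J}$.

\emph{Conclusion.} Translate the rescaled blocks in $\xi_1$ so that they are disjoint and tend to infinity, and let $A=1$ elsewhere. The result is a Cartan--Hadamard manifold. It satisfies (\ref{bg}), because $|\nabla^k \Rm|$ is bounded on each block and is at most $1$ on all but finitely many.

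Rescaling leaves $\Theta$ unchanged and turns $K_\Lambda(t)$ into $K_{\lambda_J}(t_J) = \ell^{-n} K_\Lambda(t)$. Let $S_J$ be the supremum in (\ref{fail}). For $m=4$, (\ref{upper}) and (\ref{lower}) give
$$
(\iota')^J \les S_J (2^{-J/2} + \ell^n),
$$
so $S_J \ges (\sqrt 2 \iota')^J \to \infty$. For $m=6$ and $\Theta$ replaced by $1$, (\ref{lower}) gives $S_J \ges (\iota')^J \to \infty$.
\end{proof}

\subsection{Loss of a power at fixed time}
\begin{proof}[Proof of Theorem \ref{thm3}]
We truncate the sextic profile, so that $Q$ grows only exponentially in $J$. Let
$$
\varphi(\eta) = (1+\eta^6)^{1/6} - 1.
$$
This function is convex, $|\varphi'| \leq 1$, and its higher derivatives are bounded. On $\Sigma$, $1+\eta^6$ is nonzero with argument in $[0, 3\pi/4]$, so $\varphi$ is a profile.

Fix $\kappa<1/6$ as in Proposition \ref{profiles}. As $\tau \to 0$, the profiles $w^\tau(\eta) = 6\kappa \tau^{-3} \varphi(\sqrt \tau \eta)$ converge to $w_{\mathrm{VI}}$ pointwise on $\Sigma$. By dominated convergence in (\ref{gain}), $I(w^\tau) \to I(w_{\mathrm{VI}})$. So there exist $R \geq R_0$ and $\iota'>1$ such that $|I(w^\tau)| - C_0 R^{-1/2} \geq \iota'$ for all $\tau \leq 1/R$.

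Given $J$, let $\tau_j = R^{j-2J}$ for $0 \leq j \leq J$ and $w_j = w^{\tau_j}$. Then $\phi_j = 6\kappa \tau_j^{-3} \varphi$, so
$$
|\phi_j^{(k)}| \les S := R^{6J} \text{ for } k \geq 1.
$$
Consider the norm
$$
\|v\|_* = \sum_{k+l \leq 17} S^{-k-l} \|\eta^k \partial_\eta^l v\|_{L^2(\R)}.
$$
For $0 \leq \sigma \leq 1$, multiplication by $e^{i\sigma \phi_j}$ is bounded in this norm by an absolute constant. For $\sigma \geq 0$ the operator $e^{i\sigma \partial_\eta^2}$ has norm $O((1+\sigma)^{17})$, since $\eta e^{i\sigma \partial_\eta^2} = e^{i\sigma \partial_\eta^2} (\eta - 2i\sigma \partial_\eta)$. Hence $\|v(s)\|_* \les C^J (1+\tau_{J+1})^{17} \tau_0^{-9}$.

It follows that there is a constant $\Gamma \geq R^6$ with the following property. For any $t_0$, the choice $Q=\Gamma^J$ satisfies (\ref{Q}) and $Q \geq J+\tau_0^{-1}$ whenever $\tau_{J+1} \leq t_0$ and $J$ is large depending on $t_0$. Set
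$$
h = Q^{-2n-4},\ \lambda_J = \Lambda = h^{-6} = \Gamma^{6(2n+4)J}.
$$

The block (\ref{block}) does not depend on $\tau_{J+1}$. Its lenses satisfy the hypotheses of Proposition \ref{bounded} uniformly in $J$, with $D = 2\Lambda h$ and $\psi = (2\Lambda^2 h)^{-1} \phi_j$. Its total curvature, in the surface factor, has absolute value
$$
\iint a_{\eta\eta} \dd \xi_1 \dd \eta = \frac 1 \Lambda \sum_{j=1}^J \int_\R \phi_j'' \dd \eta \leq \frac {2JS} \Lambda,
$$
which is summable in $J$. Place the blocks with $J \geq J_0$ side by side, without rescaling. We obtain a Cartan--Hadamard manifold satisfying (\ref{bg}), and the total curvature is arbitrarily small for large $J_0$.

Fix $t>0$. For large $J$, the time $\tau_{J+1} = t - \tau_1 - \ldots - \tau_J - Jh$ lies in $[t/2, t]$ and exceeds $R\tau_J$. By Propositions \ref{cascade} and \ref{paraxial},
$$
\|e^{it\Delta} \beta(P/\lambda_J)\|_{L^1 \to L^\infty} \geq c_t (\iota')^J - C_t Q^{-1}.
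$$
This proves the claim for any $\theta < \log \iota'/(6(2n+4) \log \Gamma)$. The same bound holds for $\beta \equiv 1$, so $e^{it\Delta}$ is unbounded from $L^1$ to $L^\infty$. For $t<0$, apply the result to $\overline \beta$ and take adjoints. The case $t=0$ is clear.
\end{proof}

\subsection{Spectral projections and Strichartz estimates}
\begin{proof}[Proof of Theorem \ref{thm4}]
Let $\mc U(t) = \mathbf 1_{[0, \lambda^{-2/3-\epsilon}]}(t) e^{it\Delta} \beta(P/\lambda)$. These operators are uniformly bounded on $L^2$. By Theorem \ref{thm1} for $|\beta|^2$, $\|\mc U(t) \mc U(s)^*\|_{L^1 \to L^\infty} \les |t-s|^{-n/2}$. These are the hypotheses of \cite[Theorem 1.2]{KeeTao}, whose conclusion is (\ref{str}).

For (\ref{st}) we follow Stein's proof of the restriction theorem \cite{Ste}. Take $\beta \geq 0$ with $\beta=1$ on $[1, 3/2]$. Take $\gamma \in C^\infty_c((-1, 1))$ such that $\check \gamma(\tau) = \int e^{it\tau} \gamma(t) \dd t$ is nonnegative and at least $1$ on $[0, 1]$. The family of distributions $|t|^\alpha/\Gamma(\frac {\alpha+1} 2)$, where $\Gamma$ is now Euler's function, is entire in $\alpha$. Define
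$$
\mc S_\alpha = \frac {e^{\alpha^2}}{\Gamma(\frac {\alpha+1} 2)} \int_\R |t|^\alpha \gamma(\delta t) e^{it(P-\lambda)} \beta(P/\lambda) \dd t.
$$

The Fourier transform of this distribution is $2^{\alpha+1} \sqrt \pi |\tau|^{-\alpha-1}/\Gamma(-\frac \alpha 2)$, a bounded function when $\Re \alpha=-1$. As $\delta^{-1} \check \gamma(\cdot/\delta)$ is bounded in $L^1$,
$$
\|\mc S_\alpha\|_{L^2 \to L^2} \les 1 \text{ for } \Re \alpha = -1.
$$
Only times $|t| \leq 1/\delta \leq \lambda^{1/3-\epsilon}$ occur in $\mc S_\alpha$, and for them $|W_\lambda| \les B_N + \lambda^{-N}$ by Theorem \ref{thm1}. Integrating in $t$,
$$
\|\mc S_\alpha\|_{L^1 \to L^\infty} \les \lambda^{\frac {n-1} 2} \text{ for } \Re \alpha = \frac {n-1} 2,\ \|\mc S_0\|_{L^1 \to L^\infty} \les \lambda^{n-1}.
$$
Stein's interpolation theorem gives $\|\mc S_0\|_{L^{q'} \to L^q} \les \lambda^{\frac {n-1}{n+1}}$ for $q = \frac {2(n+1)}{n-1}$. Interpolating with $q=\infty$, we get $\|\mc S_0\|_{L^{q'} \to L^q} \les \lambda^{n-1-2n/q}$ in the whole range.

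Finally, $\mc S_0 = \pi^{-1/2} \delta^{-1} \check \gamma((P-\lambda)/\delta) \beta(P/\lambda)$, so
$$
\|\mathbf 1_{[\lambda, \lambda+\delta]}(P) f\|_{L^2}^2 \les \delta \la \mc S_0 f, f \ra \les \delta \lambda^{n-1-2n/q} \|f\|_{L^{q'}}^2.
$$
This is the dual of (\ref{st}).
\end{proof}

\begin{thebibliography}{BuGeTz}
\bibitem[AnkPie]{AnkPie} J.-P.~Anker, V.~Pierfelice, \emph{Nonlinear Schr\"{o}dinger equation on real hyperbolic spaces}, Ann.~Inst.~H.~Poincar\'{e} Anal.~Non Lin\'{e}aire 26 (2009), pp.~1853--1869.
\bibitem[Bec]{Bec} M.~Beceanu, \emph{Dispersive estimates for Schr\"{o}dinger's and wave equations on Riemannian manifolds}, preprint, arXiv:2501.06957.
\bibitem[Ber]{Ber} P.~B\'{e}rard, \emph{On the wave equation on a compact Riemannian manifold without conjugate points}, Math.~Z.~155 (1977), pp.~249--276.
\bibitem[BuGeTz]{BuGeTz} N.~Burq, P.~G\'{e}rard, N.~Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"{o}dinger equation on compact manifolds}, Amer.~J.~Math.~126 (2004), pp.~569--605.
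\bibitem[Che]{Che} X.~Chen, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds III: Global-in-time Strichartz estimates without loss}, Ann.~Inst.~H.~Poincar\'{e} Anal.~Non Lin\'{e}aire 35 (2018), pp.~803--829.
\bibitem[CheHas]{CheHas} X.~Chen, A.~Hassell, \emph{Resolvent and spectral measure on non-trapping asymptotically hyperbolic manifolds II: Spectral measure, restriction theorem, spectral multipliers}, Ann.~Inst.~Fourier 68 (2018), pp.~1011--1075.
\bibitem[ChrWun]{ChrWun} H.~Christianson, J.~Wunsch, \emph{Local smoothing for the Schr\"{o}dinger equation with a prescribed loss}, Amer.~J.~Math.~135 (2013), pp.~1601--1632.
\bibitem[Eic]{Eic} J.~Eichhorn, \emph{The boundedness of connection coefficients and their derivatives}, Math.~Nachr.~152 (1991), pp.~145--158.
\bibitem[Ger]{Ger} P.~Germain, \emph{$L^2$ to $L^p$ bounds for spectral projectors on thin intervals in Riemannian manifolds}, preprint, arXiv:2306.16981.
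\bibitem[Gla]{Gla} G.~Glaeser, \emph{Racine carr\'{e}e d'une fonction diff\'{e}rentiable}, Ann.~Inst.~Fourier 13 (1963), pp.~203--210.
\bibitem[Goo]{Goo} J.~Goodman, \emph{Introduction to Fourier Optics}, McGraw--Hill, 1968.
\bibitem[HasTac]{HasTac} A.~Hassell, M.~Tacy, \emph{Improvement of eigenfunction estimates on manifolds of nonpositive curvature}, Forum Math.~27 (2015), pp.~1435--1451.
\bibitem[HasWun]{HasWun} A.~Hassell, J.~Wunsch, \emph{The Schr\"{o}dinger propagator for scattering metrics}, Ann.~of Math.~162 (2005), pp.~487--523.
\bibitem[HSTZ]{HSTZ} X.~Huang, C.~Sogge, Z.~Tao, Z.~Zhang, \emph{Lossless Strichartz and spectral projection estimates on unbounded manifolds}, preprint, arXiv:2504.07238.
\bibitem[JiaZha]{JiaZha} Q.~Jia, J.~Zhang, \emph{The effect of geometric focusing on dispersive estimates for Schr\"{o}dinger and wave equations}, preprint, arXiv:2606.09280.
\bibitem[KeeTao]{KeeTao} M.~Keel, T.~Tao, \emph{Endpoint Strichartz estimates}, Amer.~J.~Math.~120 (1998), pp.~955--980.
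\bibitem[Kee]{Kee} B.~Keeler, \emph{A logarithmic improvement in the two-point Weyl law for manifolds without conjugate points}, arXiv:1905.05136.
\bibitem[MinPle]{MinPle} S.~Minakshisundaram, \AA.~Pleijel, \emph{Some properties of the eigenfunctions of the Laplace-operator on Riemannian manifolds}, Canad.~J.~Math.~1 (1949), pp.~242--256.
\bibitem[NonZwo]{NonZwo} S.~Nonnenmacher, M.~Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math.~203 (2009), pp.~149--233.
\bibitem[Sch]{Sch} R.~Schubert, \emph{Semiclassical wave propagation for large times}, preprint, arXiv:0705.0134.
\bibitem[SeToHe]{SeToHe} M.~Sep\'{u}lveda, S.~Tomsovic, E.~Heller, \emph{Semiclassical propagation: how long can it last?}, Phys.~Rev.~Lett.~69 (1992), p.~402.
\bibitem[Ste]{Ste} E.~Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.
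\bibitem[TomHel]{TomHel} S.~Tomsovic, E.~Heller, \emph{Long-time semiclassical dynamics of chaos: the stadium billiard}, Phys.~Rev.~E 47 (1993), p.~282.
\bibitem[Vle]{Vle} J.~Van Vleck, \emph{The correspondence principle in the statistical interpretation of quantum mechanics}, Proc.~Natl.~Acad.~Sci.~USA 14 (1928), pp.~178--188.
\end{thebibliography}
\end{document}
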